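\documentclass[a4paper,11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newenvironment{remark}{\medskip\par\noindent\refstepcounter{theorem}{\bf Remark \thetheorem}\hspace{\labelsep}}{\medskip\par}
\newenvironment{example}{\medskip\par\noindent\refstepcounter{theorem}{\bf Example \thetheorem}\hspace{\labelsep}}{\medskip\par}
\newenvironment{pf}{\noindent Proof:\par}{$\Box$\bigskip\par}
\newcommand{\chap}[2]{\newpage\begin{center}{\bf\large Chapter #1

#2}\end{center}}
\newcommand{\sect}[1]{\begin{center}{\large #1}\end{center}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\cL}{{\cal L}}
\newcommand{\bB}{{\bf B}}
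\newcommand{\bm}{{\bf m}}
\newcommand{\bP}{{\bf P}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\len}{\operatorname{len}}

\begin{document}
\baselineskip = 15pt

\title{\large Rock blocks of finite general linear groups, in arbitrary defect.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Rock blocks of the finite general linear groups in non-describing characteristic, up to Morita equivalence, with no restriction on their defect groups. A Rock block of weight $w$ is equivalent to an explicit order, a twisted $w^{th}$ symmetric power of a Brauer tree algebra. This order is built from Hecke algebras on at most $w$ letters and from character rings of defect groups, and we give a basis for it. Consequently, every block of $GL_n(q)$ in non-describing characteristic is derived equivalent to a tensor product of such orders.
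\end{abstract}

\begin{center}{\bf\large Contents.}\end{center}

Introduction.

I. Hecke categories, and finite general linear groups.

II. A local model.

III. Gelfand--Graev modules, and Jucys--Murphy determinants.

IV. Ribbons inside Rock blocks.

References.

\newpage
\begin{center}{\bf\large Introduction}\end{center}

In type $A$ representation theory, blocks of the same weight are derived equivalent \cite{CR}. To understand all of them homologically, it is enough to understand one of each weight, and the Rock blocks are the natural candidates. J. Chuang and R. Kessar proved that a Rock block of a symmetric group with abelian defect groups is Morita equivalent to a wreath product of the block of weight one \cite{CK}. W. Turner and H. Miyachi did the same for finite general linear groups \cite{T1}, \cite{Mi}. These theorems led to the proof of Brou\'e's conjecture for both families.

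Turner's memoir \cite{T2} asks what replaces the wreath product when the defect groups are not abelian. It treats four species: symmetric groups, Hecke algebras, $q$-Schur algebras, and finite general linear groups. For the first two it predicts that the answer is a Schiver double, and A. Evseev and A. Kleshchev proved this \cite{EK2}, building on \cite{Ev}, \cite{EK1}. For $q$-Schur algebras it makes a related prediction; see also \cite{KM}. Kleshchev has since treated double covers of symmetric groups \cite{Kl}, and D. Munasinghe and B. Webster have proposed local models for quiver Hecke algebras in general \cite{MW}.

The fourth species is the largest. Up to Morita equivalence, the $q$-Schur algebra is a quotient of the group algebra of $GL_n(q)$, and the Hecke algebra is a truncation of that quotient. Here the memoir stops at abelian defect, and offers no conjecture beyond it. We know of no later statement, proved or conjectured, which describes these Rock blocks in nonabelian defect.

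\bigskip

There is a reason why the known pattern cannot simply be repeated. Let $l$ be the characteristic, and $p$ the order of $q$ modulo $l$. The block of weight one is a Brauer tree algebra. Its tree is a line with $p$ edges, and the exceptional vertex, at one end, carries cuspidal characters of $GL_p(q)$. Every ordinary character of a wreath product, or of a generalised Schur algebra, on this algebra is assembled from characters of the tree. But once the weight reaches $l$, a block also contains characters induced from cuspidal characters of $GL_{pl}(q)$, then of $GL_{pl^2}(q)$, and so on. These do not appear on the tree at all.

We define an order $\cL_q(w)$ which accommodates them. We place a tower of Hecke algebras at each ordinary vertex of the tree, and at each cuspidal character just mentioned. Each edge of the tree gives a family of objects, made of exterior and symmetric powers. The order is generated by the maps which split and merge these objects, by the arrows of the Brauer tree algebra, and by one commutative ring for each object. On the exceptional edge this ring consists of the fusion-stable characters of a defect group. The definition involves neither $n$ nor the core of the block.

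\bigskip

\noindent{\bf Theorem} (theorem~\ref{main}) {\it Let $l$ be a prime which does not divide $q$, and let $w \geq 1$. Every Rock block of weight $w$ of a group $GL_n(q)$, over a large enough $l$-adic ring $\cO$, is Morita equivalent to $\cL_q(w)$. This order has an explicit basis, indexed by decorated integer matrices.}

\bigskip

It follows that every $l$-block of $GL_n(q)$ is derived equivalent to a tensor product of orders of this kind (corollary~\ref{all}).

\bigskip

Chapter one collects what we need concerning Hecke algebras and general linear groups. The calculus of splits and merges is that of \cite{CKM}, in a different normalisation.

In chapter two we define $\cL_q(w)$, state the main theorem, and exhibit a lattice in $\cL_q(w)$ of unit discriminant.

Chapter three contains the main new tool. We show that certain determinants, which extend the symmetric functions in Jucys--Murphy elements to all cuspidal series at once, act integrally on products of Gelfand--Graev modules (lemma~\ref{words}). This may be viewed as a finite counterpart of the local Langlands correspondence in families of D. Helm and G. Moss \cite{HM}, although that theory is not used. The determinants allow us to remove unit factors from the merge maps (proposition~\ref{renorm}). For Hecke algebras, this removal is the idea behind the isomorphism of J. Brundan, Kleshchev and R. Rouquier \cite{BK}, \cite{Ro}, which V. Miemietz and C. Stroppel extended to affine Schur algebras \cite{MS}.

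In chapter four we realise the generators of $\cL_q(w)$ inside a Rock block, and compare discriminants. The projective modules we use on the ordinary edges are modelled on those of Evseev and Kleshchev. The strategy of finishing with a symmetrising form is also theirs \cite{EK1}, \cite{EK2}. Their theorem is not used.

\chap{I}{Hecke categories, and finite general linear groups.}

As in \cite{T2}, $l$ is a prime, $q$ is a prime power coprime to $l$, and $p$ is the multiplicative order of $q$ modulo $l$. Let $(K,\cO,k)$ be an $l$-modular system, where $K$ is a finite extension of $\mathbb{Q}_l$, large enough for the finitely many groups in play. We write $a \sim b$ if $a/b$ is a unit of $\cO$.

\sect{Splits and merges.}

Let $z \in \cO^\times$ be of infinite order. Let $H_n(z)$ be the Hecke algebra of $\Sigma_n$ over $K$, with $(T_i-z)(T_i+1)=0$. Let $\cW_z$ be the additive, idempotent complete monoidal category generated by an object $V$ with $\End(V^{\otimes n}) = H_n(z)$. It is semisimple, and braided by $T$.

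Let $\Lambda^n$ and $S^n$ be the images in $V^{\otimes n}$ of $\sum_x T_x$ and of $\sum_x (-z)^{-\len x}T_x$. We label simple objects by partitions so that $\Lambda^n$ is a column and $S^n$ is a row. Put $z_\Lambda = z$ and $z_S = z^{-1}$.

Let $X$ be $\Lambda$ or $S$. The \emph{split} $\Delta_{a,b}: X^{a+b} \to X^a \otimes X^b$ is the inclusion. The \emph{merge} $m_{a,b}: X^a \otimes X^b \to X^{a+b}$ is the projection, multiplied by the Gaussian binomial coefficient $\binom{a+b}{a}_{z_X}$. The \emph{crossing} $c_{a,b}: X^a \otimes X^b \to X^b \otimes X^a$ is the braiding defined by $T$ if $X = \Lambda$, and by $-z^{-1}T$ if $X=S$. Decomposing $\Sigma_n$ into double cosets of Young subgroups shows that $\bigoplus X^n$ is a braided bialgebra.

Now take a finite set of \emph{vertices} $v$, with degrees $d_v \geq 1$ and parameters $z_v$, and form the tensor product of categories $\cW = \boxtimes_v \cW_{z_v}$. A \emph{colour} is a set of vertices, each marked with a type $X_v \in \{\Lambda,S\}$. Given a colour, let $D(m)$ be the set of families $(n_v)$ of non-negative integers, supported on that colour, with $\sum d_vn_v = m$. The \emph{strand} of this colour and of size $m$ is the object
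$$P^m = \bigoplus_{n \in D(m)} \boxtimes_v X_v^{n_v}.$$
Splits, merges and crossings for strands of one colour are defined vertex by vertex. A function on $D(m)$ acts on $P^m$ by a scalar on each summand. We call such an endomorphism a \emph{dot}.

\begin{lemma} \label{cross}
The crossings of a colour are $\mathbb{Z}$-linear combinations of composites of its splits and merges.
\end{lemma}
\begin{pf}
The bialgebra axiom gives
$$\Delta_{b,a}m_{a,b} = \sum_{s \geq 0} (m_{s,b-s} \otimes m_{a-s,s})(1 \otimes c_{a-s,b-s} \otimes 1)(\Delta_{s,a-s} \otimes \Delta_{b-s,s}).$$
The term $s=0$ is $c_{a,b}$. Use induction on $a+b$.
\end{pf}

\sect{Seminormal form.}

Simple objects of $\cW$ are multipartitions $\chi = (\chi_v)$. A box $b$ of $\chi_v$ has degree $d_v$, and we put $X_b = z_v^{\,row(b)-col(b)}$.

Let $P$ be a tensor product of strands. A \emph{pattern} for $P$ on $\chi$ is a division $\bB = (B_1,B_2,\ldots)$ of the boxes of $\chi$, with one part for each strand, subject to three conditions. Each $B_1 \cup \ldots \cup B_i$ is a multipartition. The part $B_i$ is supported on the colour of the $i^{th}$ strand, and its degree is the size of that strand. Finally, $B_i$ is a vertical strip at vertices of type $\Lambda$, and a horizontal strip at vertices of type $S$.

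For boxes $b,b'$ at one vertex, of parameter $z$, put
$$\zeta(b,b') = \frac{X_b - zX_{b'}}{X_b - X_{b'}},$$
and define numbers ${\sf s}(b,b')$, ${\sf m}(b,b')$ according to the type of the vertex:
\begin{equation} \label{table}
\Lambda: \ {\sf s} = 1, \ {\sf m} = \zeta(b,b'); \qquad
S: \ {\sf s} = X_{b'} - zX_b, \ {\sf m} = \frac{z^{-1}}{X_{b'}-X_b}.
\end{equation}
For boxes at different vertices, put $\zeta = {\sf s} = {\sf m} = 1$. We extend functions of pairs of boxes to pairs of sets multiplicatively, so that ${\sf s}(B,B') = \prod_{b \in B, b' \in B'} {\sf s}(b,b')$.

\begin{lemma} \label{semi}
The spaces $\Hom(\chi,P)$ have bases $v_\bB$, indexed by patterns, in which splits and merges act by
$$v_{(\ldots,C,\ldots)} \mapsto \sum_{C = B \sqcup B'} {\sf s}(B,B') v_{(\ldots,B,B',\ldots)}, \qquad
v_{(\ldots,B,B',\ldots)} \mapsto {\sf m}(B,B') v_{(\ldots,B \cup B',\ldots)}.$$
Terms which are not indexed by patterns are omitted. The vector $v_\bB$ does not depend on the types of the strands of size one.
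\end{lemma}
\begin{pf}
We may assume there is one vertex, of degree one. If all strands have size one, then patterns are standard tableaux $t$. We take Young's seminormal basis, in the normalisation of \cite{Ram}:
$$(1+T_i)v_t = \zeta(b_i,b_{i+1})(v_t + v_{s_it}).$$
Here $b_i$ is the box containing $i$, and $v_{s_it}=0$ if $s_it$ is not standard.

In general, say that $t$ refines $\bB$ if it fills $B_1$ first, then $B_2$, and so on. In that case let ${\sf s}_t$ and ${\sf m}_t$ be the products of ${\sf s}(b,b')$ and of ${\sf m}(b,b')$, over pairs in the same part with $b$ filled before $b'$. These numbers are non-zero, because two boxes of a strip on neighbouring diagonals are adjacent. Put $v_\bB = \sum {\sf s}_t v_t$, summed over the $t$ which refine $\bB$. Let $v_\bB^*$ be the linear form with value ${\sf m}_t$ on these $v_t$, and zero on the others.

We have $\zeta(b,b') + \zeta(b',b) = 1+z$, and $\zeta(b,b')=0$ if $b'$ is immediately to the right of, or above, $b$. It follows that when $i,i+1$ lie in one strand, $T_i$ acts on both $v_\bB$ and $v^*_\bB$ as $z$ in type $\Lambda$, and as $-1$ in type $S$. By Pieri's rule, the $v_\bB$ form a basis of $\Hom(\chi,P)$. The formula for splits is clear.

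By \cite{Mac}, III(1.4), $v_\bB^*(v_\bB)$ is the product of the factorials $[|B_i|]!_{z_X}$; orderings which are not standard contribute zero to that identity. Hence the map which merges strands of size one into $P$ is $v \mapsto \sum_\bB v_\bB^*(v)v_\bB$. The formula for merges follows by associativity.
\end{pf}

Multiplying all the $X_b$ at one vertex by a constant only rescales this basis.

\sect{Traces.}

Let $Y,Y' \in \cW_z$ be tensor products of exterior and symmetric powers, of sizes $(m_r)$ and $(m'_s)$, with sum $n$. Let $a = (a_{rs})$ be a matrix of non-negative integers with these row and column sums, such that $a_{rs} \leq 1$ whenever the two types differ. Define $\varphi_a: Y \to Y'$ as follows. Split the $r^{th}$ factor into pieces of sizes $a_{r1},a_{r2},\ldots$, reorder the pieces by the shortest positive braid in $T$, and merge them along the columns of $a$.

Let ${\sf t}$ be the trace on $H_n(z)$ with ${\sf t}(T_x) = (1-z)^{-n}\delta_{x,1}$. It extends to the endomorphism rings of all objects of degree $n$. By the hook formula for Schur elements, it is a combination of the irreducible characters $\chi$, with coefficients $\sim \prod_h (1-z^h)^{-1}$, where $h$ runs over the hook lengths of $\chi$.

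\begin{lemma} \label{trace}
The $\varphi_a$ form a basis of $\Hom(Y,Y')$. We have ${\sf t}(\varphi_a\varphi_{a'}) = 0$ unless $a'$ is the transpose of $a$, and in that case
$${\sf t}(\varphi_a \varphi_{a'}) \sim \prod_{r,s} \prod_{i=1}^{a_{rs}} (1-z^i)^{-1}.$$
\end{lemma}
\begin{pf}
The idempotent defining $Y$ is $e = \pi^{-1} \sum \epsilon(x)T_x$, summed over a Young subgroup. Here $\epsilon(x)$ is a product of factors $1$ or $(-z)^{-\len}$, and $\pi = \sum \epsilon(x)^2z^{\len x}$. Define $e',\pi'$ likewise for $Y'$.

The matrix $a$ gives a minimal double coset representative $d$. Let $\pi_a$ be the corresponding sum over the intersection of the two Young subgroups, after conjugation by $d$. Then $\pi_a \sim \prod [a_{rs}]!_z$, and $\varphi_a = (\pi'/\pi_a)e'T_de$. Our condition on $a$ says that the two characters agree on this intersection. So the first claim is Mackey's formula.

Since ${\sf t}(T_xT_y) = (1-z)^{-n}z^{\len x}\delta_{x,y^{-1}}$, different double cosets are orthogonal, and
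$${\sf t}(e'T_deT_{d^{-1}}) = (1-z)^{-n}z^{\len d}\pi_a/\pi\pi'.$$
Multiply by $\pi\pi'/\pi_a^2$.
\end{pf}

\sect{Finite general linear groups.}

Let $G_n = GL_n(q)$, and write $\circ$ for Harish-Chandra induction. Let $\Omega$ be the set of orbits of $y \mapsto y^q$ on roots of unity of $l$-power order. We only consider orbits of bounded size, which we assume lie in $K$. The size of an orbit $o \neq \{1\}$ is $p$ times a power of $l$.

Let $\Gamma_n$ be the component of the Gelfand--Graev $\cO G_n$-module in the unipotent blocks. It is projective. For a composition $\nu$, put $\Gamma_\nu = \Gamma_{\nu_1} \circ \Gamma_{\nu_2} \circ \cdots$.

\begin{theorem} \label{known}
(a) (J. A. Green \cite{Gr}, P. Fong and B. Srinivasan \cite{FS}; see \cite{BDK}) The irreducible characters in the unipotent blocks of $G_n$ are the multipartitions $\chi = (\chi_o)_{o \in \Omega}$ with $\sum |o||\chi_o| = n$. We have
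$$\chi(1) = \prod_{i=1}^n (q^i-1) \prod_o \Big( q^{|o|n(\chi_o)} \prod_h (q^{|o|h}-1)^{-1} \Big),$$
where $h$ runs over the hook lengths of $\chi_o$, and $n(\lambda) = \sum (i-1)\lambda_i$. The block of $\chi$ is determined by the $p$-core $\rho$ of $\chi_{\{1\}}$. If $n = |\rho| + pw$, this block has weight $w$, and its simple modules are equinumerous with the $p$-tuples of partitions of total size $w$.

\bigskip

(b) (A. Joyal and R. Street \cite{JS}; see \cite{BDK}, 2.5) Under $\circ$, the $K$-representations in the unipotent blocks form a monoidal category equivalent to $\cW^G = \boxtimes_{o \in \Omega} \cW_{q^{-|o|}}$, where $o$ has degree $|o|$. The module $K\Gamma_n$ corresponds to the strand of size $n$ for the colour $\Omega$, with every vertex of type $\Lambda$.

\bigskip

(c) (Helm \cite{He}, T.-J. Li and J. Shotton \cite{LS}) The ring $\End(\Gamma_n)$, as a ring of functions of $(n_o)$, is generated over $\cO$ by the coefficients of the polynomial $\prod_o \prod_{y \in o}(t-y)^{n_o}$. $\Box$
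\end{theorem}

In (b), our generator $T$ is $-q^{-|o|}$ times the usual one.

Represent a $p$-core $\rho$ on an abacus, with $N_u$ beads on runner $u$, for $u = 0,\ldots,p-1$. The block of weight $w$ and core $\rho$ is a \emph{Rock block} if this can be done with $N_u \geq N_{u-1} + w-1$ for $1 \leq u \leq p-1$. When $p=1$, every unipotent block is a Rock block. For fixed $q$ and $w$, all Rock blocks are connected by Scopes moves (\cite{T2}, chapter VI), and are therefore Morita equivalent \cite{Jo}.

\chap{II}{A local model.}

\sect{Definition.}

Put $z = q^{-p}$. Let $\theta \in \mathbb{Z}_l$ be the $p^{th}$ root of $z$ which is congruent to $1$ modulo $l$. Let $\cW$ be the category with the following vertices.
\begin{description}
\item (i) The \emph{ordinary} vertices $u = 0,\ldots,p-1$, with $d_u = 1$ and $z_u = z$.
\item (ii) The \emph{exceptional} vertices $o \in \Omega$, $o \neq \{1\}$, with $d_o = |o|/p$ and $z_o = \theta^{d_o}$.
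\end{description}

There are $p$ colours, one for each edge of the Brauer tree. Colour $0$ consists of vertex $0$ and the exceptional vertices, all of type $\Lambda$. For $1 \leq j \leq p-1$, colour $j$ consists of vertex $j-1$, of type $S$, and vertex $j$, of type $\Lambda$. We write $P_j^m$ and $D_j(m)$ for the strands and index sets of colour $j$. Thus
$$P_j^m = \bigoplus_{a+b=m} S_{j-1}^a \boxtimes \Lambda_j^b \qquad (j \geq 1).$$

We single out rings of dots $E_j(m)$. Let $E_0(m)$ be the $\cO$-algebra of functions on $D_0(m)$ generated by the coefficients of
$$(t-1)^{pn_0} \prod_{o \neq \{1\}} \prod_{y \in o} (t-y)^{n_o}.$$
By theorem~\ref{known}(c), $E_0(m) = \End(\Gamma_{pm})$. For $j \geq 1$, let $E_j(m)$ be the $\cO$-algebra generated by the function $z^{n_j}$.

The strands $P_j^1$ and $P_{j+1}^1$ have one common summand, the object $V$ at vertex $j$. The \emph{arrows} $P_j^1 \to P_{j+1}^1$ and $P_{j+1}^1 \to P_j^1$ act on this summand as $1$ and $1-z$ respectively, and as zero on the others.

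A \emph{shape} of weight $w$ is a sequence $\bm = ((j_1,m_1),(j_2,m_2),\ldots)$, with $j_1 \leq j_2 \leq \ldots$, with $m_r \geq 1$, and with $\sum m_r = w$. Put $P_\bm = P_{j_1}^{m_1} \otimes P_{j_2}^{m_2} \otimes \cdots$, and $P = \bigoplus_\bm P_\bm$.

\begin{definition}
The order $\cL_q(w)$ is the $\cO$-subalgebra of $\End(P)$ generated by the identity maps of the $P_\bm$, and by the maps $1 \otimes g \otimes 1: P_\bm \to P_{\bm'}$, where $g$ is a split, a merge, an arrow, or a dot in some $E_j(m)$.
\end{definition}

\begin{example}
Let $w=1$. For $j \geq 1$, the ring $E_j(1)$ consists of the pairs in $\cO^2$ which are congruent modulo $1-z \sim q^p-1$. The order $\cL_q(1)$ is the Brauer tree order of a line with $p$ edges, whose exceptional vertex lies at the end of edge $0$.
\end{example}

\sect{The structure theorem.}

Let $\bm = (j_r,m_r)_r$ and $\bm' = (j'_s,m'_s)_s$ be shapes. A matrix $a$ of non-negative integers, with row sums $m_r$ and column sums $m'_s$, is \emph{admissible} if
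$$a_{rs} \leq 1 \textrm{ when } |j_r - j'_s| = 1, \qquad a_{rs} = 0 \textrm{ when } |j_r - j'_s| \geq 2.$$
Fix $\cO$-bases of the rings $E_j(m)$. A \emph{decoration} $f$ of $a$ is a choice of basis element $f_{rs} \in E_j(a_{rs})$, for each pair $(r,s)$ with $j_r = j'_s = j$.

Define $\xi_{a,f}: P_\bm \to P_{\bm'}$ as follows. Split the $r^{th}$ strand into pieces of sizes $a_{r1},a_{r2},\ldots$, and apply the dots $f_{rs}$. The piece $(r,s)$ has colour $j_r$, and we call $j'_s$ its destination. Rearrange the pieces in three steps.
\begin{description}
\item (i) Within each colour, use crossings to sort the pieces by destination. Do not cross pieces with the same destination.
\item (ii) For each $j$, use arrows to give colour $j+1$ to the pieces which travel from $j$ to $j+1$. Cross them with the pieces which travel from $j+1$ to $j$. Then use arrows to give the latter colour $j$.
\item (iii) Within each colour, use crossings to put the pieces in the lexicographic order of $(s,r)$.
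\end{description}
Finally, merge along the columns of $a$. No two pieces cross twice, and the colours are weakly increasing at every stage. By lemma~\ref{cross}, $\xi_{a,f} \in \cL_q(w)$.

\begin{theorem} \label{main}
Let $w \geq 1$.

(a) Every Rock block of weight $w$ of a group algebra $\cO GL_n(q)$ is Morita equivalent to $\cL_q(w)$.

(b) The elements $\xi_{a,f}$, for all pairs of shapes, all admissible matrices, and all decorations, form an $\cO$-basis of $\cL_q(w)$.
\end{theorem}

\begin{corollary} \label{all}
Every block of $\cO GL_n(q)$ is derived equivalent to a tensor product of orders $\cL_{q^{d_i}}(w_i)$, where $\cL_q(0) = \cO$.
\end{corollary}
\begin{pf}
By \cite{BR}, 11.8, the block is Morita equivalent to a unipotent block of a product of groups $GL_{n_i}(q^{d_i})$. By \cite{CR}, 7.18, each factor is derived equivalent to a Rock block of the same weight.
\end{pf}

The proof of theorem~\ref{main} occupies the rest of the paper.

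\sect{A discriminant.}

The product of the traces of chapter I, over all vertices, is a trace ${\sf t}$ on $\End(P)$. The coefficient of the irreducible character $\chi$ in ${\sf t}$ is
\begin{equation} \label{weights}
{\sf t}_\chi \sim \prod_v \prod_{h} (1-z_v^h)^{-1},
\end{equation}
where $h$ runs over the hook lengths of $\chi_v$.

\begin{proposition} \label{disc}
The $\xi_{a,f}$ form a $K$-basis of $\End(P)$. Their Gram determinant with respect to ${\sf t}$ is a unit of $\cO$.
\end{proposition}
\begin{pf}
For a family $n = (n_v)$, put $\omega(n) = \prod_v \prod_{i=1}^{n_v}(1-z_v^i)^{-1}$. We claim that the form $\sum_n \omega(n)f(n)f'(n)$ on $E_j(m)$ has unit discriminant. Since $E_j(m)$ has rank $|D_j(m)|$, this claim depends only on the valuations of the weights $\omega(n)$.

For $j=0$, the ring $\End(\Gamma_{pm})$ is self-dual for the weights $\chi(1)/|G_{pm}|$, where $\chi$ runs over the constituents of $\Gamma_{pm}$. These have the valuations of the $\omega(n)$, by theorem~\ref{known}(a). Indeed $q^i-1$ is a unit unless $p$ divides $i$, and $q^{|o|i}-1 \sim 1-z_o^i$. For $j \geq 1$ we have $\omega(n)^{-1} \sim \prod_{i \neq n_j}(z^{n_j}-z^i)$, with $0 \leq i \leq m$. So the claim follows from Vandermonde's determinant.

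By lemma~\ref{trace}, $\Hom(P_\bm,P_{\bm'})$ has a basis $\varphi_{\bf a} = \boxtimes_v \varphi_{a^v}$, indexed by families of matrices ${\bf a} = (a^v)$. Two colours have the same type at a common vertex exactly when they are equal. Thus $a = \sum d_va^v$ is admissible. For a given $a$, a choice of ${\bf a}$ amounts to a choice of $(a_{rs}^v)_v \in D_j(a_{rs})$ for each pair with $j_r = j'_s = j$. At the other entries there is no choice.

The crossings of a colour differ from the braiding $T$ by a unit on each summand. The braiding is natural with respect to dots and arrows. Therefore
$$\xi_{a,f} = \sum_{\bf a} u_{\bf a} \Big( \prod_{r,s} f_{rs}((a^v_{rs})_v) \Big) \varphi_{\bf a},$$
where the $u_{\bf a}$ are units independent of $f$. At an entry where the colour changes, $f_{rs}$ stands for the scalar $1$ or $1-z$ of the arrow. The transition matrix is square and invertible over $K$, which proves the first statement.

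By lemma~\ref{trace} again, the block of $a$ pairs only with the block of its transpose. The corresponding Gram matrix is $F \cdot \mathrm{diag}(u'_{\bf a} \prod_{r,s} \omega((a_{rs}^v)_v)) \cdot F'$, where the $u'_{\bf a}$ are units, and $F,F'$ are Kronecker products of square matrices of values of the $f_{rs}$. Up to a unit, its determinant is a product of powers of two kinds of factor. The first are the discriminants of the $E_j(a_{rs})$, which are units. The second, coming from a pair of opposite arrows, is $1 \cdot (1-z) \cdot (1-z)^{-1} = 1$.
\end{pf}

\chap{III}{Gelfand--Graev modules, and Jucys--Murphy determinants.}

In this chapter we work in the category $\cW^G$ of theorem~\ref{known}(b). A map $K\Gamma_\nu \to K\Gamma_{\nu'}$ is \emph{integral} if it takes $\Gamma_\nu$ into $\Gamma_{\nu'}$. Composites and Harish-Chandra products of integral maps are integral.

\sect{Splitting Gelfand--Graev modules.}

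\begin{proposition} \label{GG}
The monoidal equivalence of theorem~\ref{known}(b) may be chosen so that the splits and merges of $\cW^G$ are integral.
\end{proposition}
\begin{pf}
Let $e_n \in \cO G_n$ be the idempotent of a standard non-degenerate character of the upper unitriangular group. For a composition $\nu$, let $U_\nu$ be the unipotent radical of the standard parabolic subgroup, and $e_{U_\nu}$ its averaging idempotent. Put $e_\nu = e_{U_\nu}(e_{\nu_1} \otimes e_{\nu_2} \otimes \cdots)$. Then $\Gamma_\nu$ is the unipotent part of $\cO G_ne_\nu$. Let $x_\nu$ be the permutation matrix which reverses the order of the blocks of $\nu$ under conjugation.

For $n=a+b$ and $x = x_{(a,b)}$, define
$$\Delta': \Gamma_n \to \Gamma_{(a,b)}, \qquad m': \Gamma_{(a,b)} \to \Gamma_n$$
to be right multiplication by $e_nxe_{(a,b)}$, and by $q^{ab}e_{(a,b)}x^{-1}e_n$. Write $L = G_a \times G_b$, $U = U_{(a,b)}$ and $e_L = e_a \otimes e_b$. We have $x^{-1}e_nx = e_Le^-$, where $e^-$ is the idempotent of a linear character of the opposite group $U^-$. In particular $e_nxe_{(a,b)} = e_nxe_U$. Since $e_U$ commutes with $L$, either way of splitting $\Gamma_{a+b+c}$ into three is right multiplication by $e_{a+b+c}x_{(a,b,c)}e_{(a,b,c)}$. So $\Delta'$ is coassociative. In the same way, $m'$ is associative.

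Let $\pi',\pi''$ be constituents of $K\Gamma_a, K\Gamma_b$, with indices $(n'_o),(n''_o)$. Let $\varepsilon \in KL$ be the central idempotent of $\pi' \otimes \pi''$, and let $\pi$ be the unique common constituent of $\pi' \circ \pi''$ and $K\Gamma_n$. The composite of $\Delta'$, the projection onto $\pi' \circ \pi''$, and $m'$, is given by
$$g = q^{ab}e_nxe_U\varepsilon e_Lx^{-1}e_n.$$
It acts as a scalar $\gamma$ on $\pi$, and as zero on the other constituents of $K\Gamma_n$. So the coefficient of $1$ in $g$ is $\gamma\pi(1)/|G_n|$.

This is also the coefficient of $1$ in $q^{ab}e_U\varepsilon e_Le^-$. Multiplication $U \times L \times U^- \to G_n$ is injective, so that coefficient equals $q^{ab}|U|^{-2}\pi'(1)\pi''(1)/|L|$. Using the degree formula, we find
$$\gamma = \frac{(\pi' \circ \pi'')(1)}{\pi(1)} = \prod_o \binom{n'_o+n''_o}{n'_o}_{q^{-|o|}}.$$
This is the scalar given by the split and merge of $\cW^G$.

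The relevant spaces of maps are one dimensional. Hence, on the summand $(n',n'')$, we have $m' = \alpha(n',n'')m$ and $\Delta' = \alpha(n',n'')^{-1}\Delta$, for non-zero scalars $\alpha(n',n'')$. By associativity, $\alpha$ is a $2$-cocycle on the monoid which grades $\cW^G$. Twist the monoidal structure of the equivalence by $\alpha$.
\end{pf}

We fix such an equivalence, and use the bases of lemma~\ref{semi}. A box $b$ at the vertex $o$ has $X_b = q^{|o|(col(b)-row(b))}$.

\sect{Determinants.}

Let $\cZ_\nu$ be the ring of endomorphisms of $\Gamma_\nu$ which are diagonal in these bases. It is a finite $\cO$-algebra of functions on patterns. A member of $\cZ_\nu$ whose values are units is invertible in $\cZ_\nu$.

To a box $b$ at $o$, attach a $K$-space $M_b$ with a basis indexed by $o$, and two operators. The operator $\tau$ multiplies the basis vector $y$ by $y$. The operator $\sigma$ sends the vector $y$ to a unit multiple of the vector $y^q$, and satisfies $\sigma^{|o|} = X_b$. Thus $\tau\sigma = \sigma\tau^q$. For a part $B$ of a pattern, put $M_B = \bigoplus_{b \in B}M_b$. The dimension of $M_B$ is the size of the strand.

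In the following triad of lemmas, $B$ is the part belonging to a fixed strand of $\Gamma_\nu$. By theorem~\ref{known}(c), every symmetric polynomial over $\cO$ in the eigenvalues of $\tau$ on $M_B$ lies in $\cZ_\nu$.

\begin{lemma} \label{det}
The function $\det(\sigma \mid M_B)$ lies in $\cZ_\nu$.
\end{lemma}
\begin{pf}
Let $A$ be the union of the parts which precede $B$. Suppose $A$ and $B$ have $k_o$ and $r_o$ boxes at $o$. By lemma~\ref{cross} and proposition~\ref{GG}, the double braiding of the strand $B$ with all the earlier strands is integral.

The full twist in $H_n(z)$ acts on $\chi$ as $z^{\binom{n}{2}}\prod_{b \in \chi}X_b$, and on $\Lambda^r$ as $z^{r(r-1)}$. So the double braiding is diagonal, with value
\begin{equation} \label{double}
\prod_o q^{-|o|(k_or_o - \binom{r_o}{2})} \prod_{b \in B}X_b.
\end{equation}

Consider the polynomial $\partial(y,y') = (y^q-y'^q)/(y-y')$. Its product over an orbit of ordered pairs $(y,y')$ telescopes to $1$ if $y \neq y'$. It equals $q^{|o|}$ if $y = y' \in o$. Its product over the unordered pairs of distinct elements of $o$ is the sign $(-1)^{|o|-1}$ of a cycle.

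Hence the product of $\partial$ over pairs of eigenvalues of $\tau$, one on $M_A$ and one on $M_B$, is $\prod_o q^{|o|k_or_o}$. The product over unordered pairs of eigenvalues on $M_B$ is $\prod_o (-1)^{(|o|-1)r_o}q^{|o|\binom{r_o}{2}}$. Both are units of $\cZ_\nu$. Multiply (\ref{double}) by the first, and divide by the second. The result is $\prod_{b \in B}(-1)^{\dim M_b-1}X_b = \det(\sigma \mid M_B)$.
\end{pf}

\begin{lemma} \label{loop}
For $j \in \mathbb{Z}$, the coefficients of $\det(1+(t_1\tau^j+t_2)\sigma \mid M_B)$, as a polynomial in $t_1,t_2$, lie in $\cZ_\nu$.
\end{lemma}
\begin{pf}
Put $h = t_1\tau^j+t_2$, and $g_b = \det(h\sigma \mid M_b)$. Split the strand into two, the first of size $r$. Apply $\det(h)\det(\sigma)$ to the first, and merge again. By lemma~\ref{det}, the coefficients of the resulting map are integral. It is diagonal, with value
$$\sum \zeta(B',B \setminus B') \prod_{b \in B'}g_b,$$
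summed over subsets $B' \subset B$ of degree $r$. Subsets which do not give patterns contribute zero, so we may include them.

At a fixed vertex, $g_b$ is a constant multiple of $X_b$. We use the Hall--Littlewood identity $P_{(1^i)} = e_i$ of \cite{Mac}, III(2.8):
$$\sum_{|I| = i} \prod_{b \in I}X_b \prod_{b \in I, b' \notin I} \frac{X_b-zX_{b'}}{X_b-X_{b'}} = e_i(X).$$
It shows that our value is $\sum_{B'}\prod_{b \in B'}g_b$. Summing over $r$ gives $\prod_b(1+g_b) = \det(1+h\sigma \mid M_B)$.
\end{pf}

We recall S. Amitsur's formula \cite{Am}. For square matrices $A_1,\ldots,A_N$,
\begin{equation} \label{amitsur}
\det\Big(1-\sum t_iA_i\Big) = \prod_{x} \det(1-t^xA_x),
\end{equation}
as power series in commuting variables $t_i$. Here $x$ runs over the Lyndon words in the letters $1,\ldots,N$, and $t^x$, $A_x$ are the corresponding products.

\begin{lemma} \label{words}
For $j \in \mathbb{Z}$ and $k \geq 1$, the characteristic polynomials of $\tau^j\sigma^k$ and of its inverse on $M_B$ have coefficients in $\cZ_\nu$.
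\end{lemma}
\begin{pf}
Write $\lambda_r(A)$ for the trace of $A$ on the $r^{th}$ exterior power. For $k=1$, lemma~\ref{loop} shows that $\lambda_r(\tau^j\sigma^k) \in \cZ_\nu$ for all $r$ and $j$. In general we use induction on $r$, and for fixed $r$, on $k$.

Take $A_1 = \tau^j\sigma$ and $A_2 = \sigma$ in (\ref{amitsur}). Every $A_x$ has the form $\tau^{j'}\sigma^{k'}$, since $\tau$ has order prime to $q$. Consider the coefficient of $(t_1t_2^{k-1})^r$. On the left it lies in $\cZ_\nu$. On the right, the word $12^{k-1}$ contributes $\pm\lambda_r(\tau^j\sigma^k)$. Every other term is, up to sign, a product of factors of three kinds: $\lambda_{r'}(\sigma)$; $\lambda_{r'}(A_x)$ with $r'<r$; and $\lambda_r(\tau^j\sigma^{k'})$ with $k'<k$. All of these lie in $\cZ_\nu$.

For the inverse, use $\lambda_r(A^{-1}) = \lambda_{\dim M_B-r}(A)/\det A$.
\end{pf}

\sect{Removing units.}

Let $b,b'$ be boxes at the same vertex $o$, and put $x = X_{b'}/X_b \neq 1$. Then
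$$\zeta(b,b') = \prod_{\alpha^{|o|} = q^{-|o|}x}(1-\alpha) \Big/ \prod_{\alpha^{|o|} = x}(1-\alpha).$$
Define $\kappa(b,b')$ by the same formula, keeping only those roots $\alpha$ which reduce to $1$ in the residue field. For boxes at different vertices, put $\kappa = 1$.

\begin{proposition} \label{renorm}
The map defined by the merge formula of lemma~\ref{semi}, with $\kappa$ in place of $\zeta$, is integral.
\end{proposition}
\begin{pf}
Let $B,B'$ be the two parts to be merged. On $\Hom_K(M_B,M_{B'})$, consider the operators
$$\sigma_0(\phi) = \sigma\phi\sigma^{-1}, \qquad D(\phi) = \sum_{i=0}^{q-1}\tau^i\phi\tau^{q-1-i}.$$
Let $C$ be a cyclic $l$-group containing all our roots of unity. The operator $D$ comes from an element of the local ring $\cO[C \times C]$ whose augmentation is $q$. So $D^{-1}$ is a fixed $\cO$-linear combination of maps $\phi \mapsto \tau^i\phi\tau^{j}$. Put $\sigma_1 = \sigma_0D^{-1}$.

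Each $\sigma_i$ is a fixed $\cO$-linear combination of tensor products $A \otimes A'$. Here $A'$ has the form $\tau^j\sigma$ on $M_{B'}$, and $A$ is the inverse transpose of such an operator on $M_B$. The coefficients of $\det(1-tA \otimes A')$ are universal integer polynomials in the $\lambda_r(A)$ and $\lambda_r(A')$. By (\ref{amitsur}) and lemma~\ref{words}, the characteristic polynomial $F_i$ of $\sigma_i$ has coefficients in $\cZ_\nu$.

The ring $\cZ_\nu$ is a product of complete local rings. By Hensel's lemma, $F_i = F_i^+F_i^-$, where on each local factor $F_i^+$ reduces to a power of $t-1$, and $F_i^-(1)$ is a unit. Put $u = F_0^-(1)/F_1^-(1) \in \cZ_\nu$.

The space $\Hom_K(M_b,M_{b'})$ decomposes according to the orbits of pairs $(y,y')$ of eigenvalues of $\tau$. On each summand, $\sigma_0$ and $\sigma_1$ permute a basis cyclically, up to scalars, and $D$ is diagonal with entries $\partial(y,y')$. If $y \neq y'$, the product of these entries is $1$, so $\sigma_0$ and $\sigma_1$ have the same eigenvalues. If $y = y' \in o$, their eigenvalues are the $|o|^{th}$ roots of $X_{b'}/X_b$ and of $q^{-|o|}X_{b'}/X_b$ respectively. Therefore $\zeta(B,B')u = \kappa(B,B')$, whenever the merge gives a pattern. Precede the merge by $u$.
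\end{pf}

\chap{IV}{Ribbons inside Rock blocks.}

Until the proof of theorem~\ref{main}, we assume $p \geq 2$. A merge between Gelfand--Graev modules now means the map of proposition~\ref{renorm}. We put $Q = q^p = z^{-1}$.

\sect{Ribbons.}

All Rock blocks of weight $w$ are Morita equivalent, so we may choose the core $\rho$ with $N_0 \geq w$ and $N_u \geq N_{u-1}+2w+2$. Number the abacus position in row $h$ of runner $u$ by $ph+u$. Moving a bead from position $s$ to $s+1$ adds a box, to which we give the \emph{label} $s$. The label differs from the content of the box by a constant. The \emph{residue} of the box is $s$ modulo $p$. We sometimes write $-1$ for the residue $p-1$.

Let $\lambda$ have core $\rho$, weight at most $w$, and quotient $[\lambda^0,\ldots,\lambda^{p-1}]$. A box of $\lambda^u$ records the move of a bead from some row $h$ of runner $u$ to row $h+1$. It gives a \emph{ribbon} in $\lambda/\rho$, with labels $ph+u,\ldots,ph+u+p-1$. We call $h$ the \emph{level} of the ribbon. It differs from the content of the box of $\lambda^u$ by a constant depending on $u$. The following lemma elaborates \cite{CK}, lemma 4.

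\begin{lemma} \label{ribbon}
Let $\lambda,\mu$ have core $\rho$, and weight at most $w$.

(a) We have $\lambda \subset \mu$ if, and only if, $\lambda^u \subset \mu^u$ for all $u$. Then $\mu/\lambda$ is the disjoint union of the ribbons of the boxes of the $\mu^u/\lambda^u$. Ribbons on different runners do not touch.

(b) A ribbon on runner $u$ is a hook. Its corner has residue $p-1$, its arm has residues $0,\ldots,u-1$, and its leg has residues $p-2,\ldots,u$.

(c) Take a domino in $\mu^u/\lambda^u$, of levels $h$ and $h+1$. Let $b$ be the box of residue $u-1$ in the ribbon of level $h$. Let $b'$ be the box of residue $u$ in the ribbon of level $h+1$. If the domino is horizontal, $b$ is immediately to the left of $b'$. If it is vertical, $b'$ is immediately above $b$.
\end{lemma}
\begin{pf}
The labels used by different runners lie in intervals which are far apart. In the interval of runner $u$, the length of a diagonal of $\lambda/\rho$ equals the length of the corresponding diagonal of $\lambda^u$. Containment of partitions is detected by lengths of diagonals, and (a) follows.

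In a rim hook, the box $s+1$ lies above the box $s$ if position $s+1$ was occupied before the hook was added. Otherwise it lies to the right. Near a bead which moves on runner $u$, the later runners are full, and the earlier runners are empty. This gives (b). The same rule, applied at position $p(h+1)+u$, gives (c).
\end{pf}

\sect{Projective modules.}

Let $\alpha_0,\ldots,\alpha_{p-1}$ be a basis of $\mathbb{Z}^p$, and put $\delta = \sum \alpha_i$. Give a box at $\{1\}$ of residue $i$ the weight $\alpha_i$. Give a box at $o \neq \{1\}$ the weight $d_o\delta$. The total weight of a part $B$ records the eigenvalues of $\sigma$ on $M_B$ in the residue field. By lemma~\ref{words}, the characteristic function of the patterns in which $B$ has a given weight is an idempotent of $\cZ_\nu$. So we may prescribe the weight of each strand of $\Gamma_\nu$, and obtain a projective summand.

We begin every sequence of strands with $|\rho|$ strands of size one, whose residues are those of a fixed standard tableau of $\rho$. The only shape they can fill is $\rho$. They give a projective module in a block of defect zero, and we cut by a primitive idempotent of its endomorphism ring. The maps used below leave these strands alone, and their entries do not depend on the tableau in $\rho$. They therefore commute with this idempotent, and we may forget the tableau.

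For $1 \leq j \leq p-1$, consider the word
$$W_j = (p-1; \ 0,1,\ldots,j-2; \ p-2,p-3,\ldots,j; \ j-1),$$
which contains each residue once. In this word,
\begin{equation} \label{order}
i \textrm{ precedes } i+1 \ \ (-1 \leq i \leq j-2), \qquad i+1 \textrm{ precedes } i \ \ (j-1 \leq i \leq p-2).
\end{equation}

Let $\bm$ be a shape of weight $w$. Replace each entry $(0,m)$ by one strand of weight $m\delta$. Replace each entry $(j,m)$, $j \geq 1$, by $p$ strands of weights $m\alpha_i$, where $i$ runs through $W_j$. We call these strands \emph{letters}. Together with the initial strands, this defines a projective module $\bP_\bm$ in our Rock block. Put $\bP = \bigoplus_\bm \bP_\bm$.

Replacing $\chi_{\{1\}}$ by its $p$-quotient identifies the irreducible characters of the block with the simple objects of degree $w$ in the category $\cW$ of chapter II.

\begin{lemma} \label{patterns}
Replacing ribbons by boxes of the quotient gives a bijection between the patterns for $\bP_\bm$ and the patterns for $P_\bm$.
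\end{lemma}
\begin{pf}
After each entry of $\bm$, the partition at $\{1\}$ has the weight of $\rho$ plus a multiple of $\delta$. It therefore has core $\rho$. By lemma~\ref{ribbon}(a), each entry adds a union of ribbons, together with exceptional boxes if its colour is $0$.

For colour $0$ the ribbons must form a vertical strip. By lemma~\ref{ribbon}(b,c), this means that they lie on runner $0$, and form a vertical strip in the quotient.

For colour $j \geq 1$, the ribbons determine the letters, and the question is whether $W_j$ adds their boxes in a legal order. By (\ref{order}) and lemma~\ref{ribbon}(b), the ribbons must lie on runners $j-1$ and $j$. By lemma~\ref{ribbon}(c), there can be no horizontal domino on runner $j$, and no vertical domino on runner $j-1$. Conversely, under these conditions each diagonal receives at most one box. The only adjacencies are then those of lemma~\ref{ribbon}(b,c), and $W_j$ respects them.
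\end{pf}

\sect{Comparison of generators.}

\begin{proposition} \label{compare}
There is an isomorphism $\End(P) \cong \End(K\bP)$, compatible with the labelling of irreducible characters, which takes $\cL_q(w)$ into $\End(\bP)$.
\end{proposition}
\begin{pf}
By lemma~\ref{patterns}, both algebras are the same product of matrix algebras. We construct integral maps whose matrices, after one rescaling of the bases, are those of the generators of $\cL_q(w)$.

\bigskip

\emph{Step 1. The function $\kappa$.} For a ribbon $r$ of level $h$ on runner $u$, put $Y(r) = Q^h$. Let $r_i$ be its box of residue $i$, for $0 \leq i \leq p-1$. Write the label of $r_i$ as $ph_i+i$. Put $y_i(r) = Q^{h_i}$, and $y_{-1}(r) = Qy_{p-1}(r)$. Then
$$y_i(r) = QY(r) \ \ (-1 \leq i<u), \qquad y_i(r) = Y(r) \ \ (u \leq i \leq p-1).$$
From the definition of $\kappa$,
\begin{equation} \label{kappa}
\kappa(r_i,r'_{i+1}) = 1-\frac{y_{i+1}(r')}{y_i(r)} \ \ (-1 \leq i \leq p-2), \qquad \kappa(r_i,r'_i) = \Big(1-\frac{y_i(r')}{y_i(r)}\Big)^{-1},
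\end{equation}
and $\kappa = 1$ on the other pairs. Below, $r$ lies in the first of two neighbouring entries and $r'$ in the second. We write $Y = Y(r)$, $Y' = Y(r')$ and $x = Y'/Y$. In $\cW$, we take $Y(r)$ as the number $X_b$ of the corresponding box of the quotient, as we may.

\bigskip

\emph{Step 2. Colour $0$.} Use the split and merge of Gelfand--Graev modules. The entries of the split are $1$. By (\ref{kappa}), a pair of ribbons on runner $0$ contributes
$$(1-zx)(1-x)^{p-1}/(1-x)^p = (1-zx)/(1-x)$$
to the merge, as in (\ref{table}).

Now take two boxes at an exceptional vertex $o$, whose contents differ by $c$. The roots of $\alpha^{|o|} = q^{|o|c}$ which reduce to $1$ are $\theta^{-c}\eta$, where $\eta^{d_o} = 1$. The product of the factors $1-\alpha$ is $1-z_o^{-c}$. So $\kappa = (1-z_o^{1-c})/(1-z_o^{-c})$, which is again the entry of (\ref{table}), for the parameter $z_o$.

The dots $E_0(m)$ are integral, by theorem~\ref{known}(c).

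\bigskip

\emph{Step 3. Colour $j \geq 1$.} Let $\varepsilon(r)$ be $1$ if $r$ lies on runner $j$, and $0$ if it lies on runner $j-1$. Thus $y_{j-1}(r) = Q^{\varepsilon(r)}Y(r)$, and $y_{p-1}(r) = Y(r)$. Apply lemma~\ref{det} to the letters $p-1$ and $j-1$. We find that $\prod Y(r)$ and $\prod Q^{\varepsilon(r)}$, taken over the ribbons of one entry, are integral units. In particular, the dots $E_j(m)$ are integral.

Two neighbouring letters $B,B'$ of different residues can be \emph{exchanged}, by merging them and splitting them in the opposite order. This sends $(B,B')$ to $\kappa(B,B')$ times $(B',B)$ if the latter is a pattern, and to zero otherwise.

To split an entry of colour $j$, split each letter in two. Then move all the first halves to the left of all the second halves, by the fewest exchanges. To merge two entries, make the reverse exchanges, and merge equal letters.

Given the initial and final patterns, there is one possible route between them. Every stage of this route is a pattern. Indeed, the condition to be checked concerns the order of pairs of adjacent boxes, and each pair is exchanged at most once. The matrix entries are therefore products over pairs of ribbons. If $i$ precedes $i'$ in $W_j$, the split acquires the factor $\kappa(r'_i,r_{i'})$, and the merge acquires $\kappa(r_{i'},r'_i)$. The merge also acquires each $\kappa(r_i,r'_i)$.

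Put $\varepsilon = \varepsilon(r)$ and $\varepsilon' = \varepsilon(r')$. By (\ref{order}) and (\ref{kappa}), the pair $(r,r')$ contributes
$$(1-x^{-1})^{j-1}(1-Q^{\varepsilon-1}x^{-1}) \qquad \textrm{and} \qquad \frac{(1-Q^{-\varepsilon}x)(1-x)^{p-j-1}}{(1-x)^{p-1}(1-Q^{\varepsilon'-\varepsilon}x)}$$
to the split and the merge respectively.

Multiply the split by the product over pairs of $Y'^j$. Multiply the merge by the product over pairs of $(-Y)^{-j}Q^{1-\varepsilon}$. Both factors are integral units. The new contributions $\tilde{\sf s}$, $\tilde{\sf m}$ satisfy
$$\tilde{\sf s} = (Y'-Y)^{j-1}(Y'-Q^{\varepsilon-1}Y), \qquad \tilde{\sf s}\,\tilde{\sf m} = \frac{(1-Q^{1-\varepsilon}x)(1-Q^{-\varepsilon}x)}{(1-x)(1-Q^{\varepsilon'-\varepsilon}x)}.$$
The second expression equals $(1-zx)/(1-x)$ if both ribbons lie on runner $j$. It equals $(1-z^{-1}x)/(1-x)$ if both lie on runner $j-1$, and $1$ otherwise. In every case it is the product ${\sf s}\,{\sf m}$ of (\ref{table}).

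\bigskip

\emph{Step 4. Rescaling.} For a ribbon $r$ in an earlier entry than $r'$, define a non-zero number $\gamma(r,r')$ as follows. If both lie on runner $u$, and $Y \neq Y'$, it is $(Y'-Y)^u$. If one lies on runner $j-1$ and the other on runner $j$, it is the number $\tilde{\sf s}$ of colour $j$. In all other cases it is $1$. Multiply each basis vector by the product of $\gamma(r,r')$ over all such pairs in its pattern.

This divides the contribution of $(r,r')$ to a split by $\gamma(r,r')$, and multiplies its contribution to a merge by the same number. Colour $0$ is unaffected, and so are the dots. In colour $j \geq 1$, the contribution to a split becomes $Y'-zY$ if both ribbons lie on runner $j-1$, and $1$ otherwise. These are the numbers ${\sf s}$ of (\ref{table}). They are non-zero, and the products ${\sf s}\,{\sf m}$ already agree. So the merges agree as well.

\bigskip

\emph{Step 5. Arrows.} An arrow changes the colour of an entry of size one. It does not change the order of the ribbons, so the rescaling of step 4 has no effect on it.

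Let $1 \leq j \leq p-2$. We pass from $W_j$ to $W_{j+1}$ by exchanging the letter $j-1$ with the letters $j,\ldots,p-2$. Only a ribbon $r$ on runner $j$ is compatible with both words. By (\ref{kappa}), the entry on such a ribbon is $1$. The entry of the reverse exchange is $\kappa(r_{j-1},r_j) = 1-z$.

Let $j=0$. Split a strand of weight $\delta$ into the letters $W_1 = (p-1,p-2,\ldots,0)$. Only a ribbon $r$ on runner $0$ survives, and the entry is $1$. The entry of the reverse merge is $\kappa(r_{p-1},r_0) = 1-z$.

These are the arrows of $\cL_q(w)$, and all generators are now accounted for.
\end{pf}

\sect{Proof of theorem~\ref{main}.}

If $p=1$, put $\bP_\bm = \Gamma_{(m_1,m_2,\ldots)}$. In this case $\cW = \cW^G$, and the conclusion of proposition~\ref{compare} follows from proposition~\ref{GG} and theorem~\ref{known}(c). So we now allow any $p$.

We first show that $\bP$ is a progenerator for the block. View the unipotent part of a character as an element of the $p^{th}$ tensor power of the ring of symmetric functions, with one factor for each runner. By lemma~\ref{patterns} and Pieri's rule, the unipotent part of the character of $\bP_\bm$ is a product, with one factor for each entry. An entry $(0,m)$ contributes $e_m^{(0)}$. An entry $(j,m)$ with $j \geq 1$ contributes $\sum_{a+b=m}h_a^{(j-1)}e_b^{(j)}$.

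By induction on $j$, these elements generate the whole tensor power. So the characters of the $\bP_\bm$ span a space whose dimension is at least the number of $p$-tuples of partitions of total size $w$. This is the number of simple modules in the block. Hence every indecomposable projective module of the block is a summand of $\bP$.

Let $L^0$ be the $\cO$-span of the $\xi_{a,f}$. By proposition~\ref{compare},
$$L^0 \subset \cL_q(w) \subset \End(\bP).$$
Since $\bP$ is projective, $\End(\bP)$ is self-dual for the trace ${\sf t}'$ whose coefficient at $\chi$ is $\chi(1)/|G_n|$. The hook lengths of $\chi_{\{1\}}$ which are divisible by $p$ are $p$ times the hook lengths of its quotient. So theorem~\ref{known}(a) and (\ref{weights}) give $\chi(1)/|G_n| \sim {\sf t}_\chi$, for every $\chi$ in the block.

Thus ${\sf t}'$ differs from ${\sf t}$ by a central element whose eigenvalues are units. Any lattice has the same discriminant for the two traces, up to a unit. By proposition~\ref{disc}, $L^0$ is a lattice of full rank and unit discriminant in $\End(\bP)$, whose discriminant is also a unit. Therefore
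$$L^0 = \cL_q(w) = \End(\bP).$$
This proves (b). Transposition of matrices is an anti-automorphism of $\cO G_n$ which fixes every block. So the block is Morita equivalent to $\End(\bP)$, as well as to its opposite. This proves (a). $\Box$

\sect{Remarks and questions.}

\begin{remark}
The coefficients of the characteristic polynomial, lifted to characteristic zero, generate the ring of Brauer characters of $GL_{pm}(q)$ in describing characteristic. Combining this with Brauer's characterisation of characters, we see that $E_0(m)$ consists of those $\cO$-combinations of characters of a Sylow $l$-subgroup of $GL_{pm}(q)$ which are stable under fusion. This Sylow subgroup is a defect group for the unipotent blocks of weight $m$. In this sense $\cL_q(w)$ is assembled from $l$-local information, together with the number $q^p$.
\end{remark}

\begin{remark}
When $w<l$, only vertices of degree one occur in $\cL_q(w)$. Comparing theorem~\ref{main} with \cite{T1}, \cite{Mi}, we see that $\cL_q(w)$ is then Morita equivalent to $\cL_q(1) \wr \Sigma_w$. When $w \geq l$, vertices of higher degree are invisible to strands of size one. They are joined to the rest of the block by the rings $E_0(m)$, for $m \geq l$.
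\end{remark}

\begin{question}
Our argument leaves two matters open.

What is a complete set of relations between the generators of $\cL_q(w)$?

We have determined the Morita type of a Rock block, but not its source algebra. Can the action of a defect group on the source algebra be read from $\cL_q(w)$?
\end{question}

\newpage
\end{document}
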